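# Minimal Heegaard surfaces of arbitrary topological index

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be an irreducible Heegaard surface of topological index $n$ in a closed oriented Riemannian 3-manifold other than $S^3$. We prove that $H$ is isotopic either to a minimal surface of Morse index at most $n$, or to the stable double cover of a one-sided minimal surface with a vertical handle attached. The case $n=1$ is the theorem of Song and Ketover–Liokumovich–Song on strongly irreducible splittings. The general case proves a conjecture of Bachman for irreducible Heegaard surfaces, up to the one-sided alternative that is already necessary for $n=1$. In particular, every Riemannian 3-torus contains an embedded minimal Heegaard surface of genus three and index at most two.

## 1. Introduction

Throughout, $M$ is a closed connected oriented Riemannian 3-manifold. Surfaces are embedded, and $|\Sigma|$ denotes area.

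Let $H\subset M$ be a closed connected separating surface. A *compressing curve* is an essential simple closed curve on $H$ that bounds an embedded disk with interior disjoint from $H$. The *disk complex* $\mathcal D(H)$ has a vertex for each isotopy class of compressing curves, and a simplex for each set of classes with disjoint representatives. Following Bachman [B2], $H$ has *topological index* $n\ge1$ if $n$ is the least integer for which some map $S^{n-1}\to\mathcal D(H)$ is not null-homotopic.

A Heegaard surface is *irreducible* if no essential curve bounds disks on both sides. In that case our complex agrees with Bachman's, whose vertices are disks. A Heegaard surface has topological index 1 exactly when it is strongly irreducible, and index 2 exactly when it is critical [B2, §2].

### Previous results

Incompressible surfaces were treated by Meeks–Simon–Yau [MSY]. Song [So] and Ketover–Liokumovich–Song [KLS] proved the conjecture of Pitts and Rubinstein. They showed that a strongly irreducible Heegaard surface in $M\not\cong S^3$ is isotopic either to a minimal surface of index at most one, or to the stable double cover of a one-sided minimal surface with a vertical handle attached. The second alternative cannot be omitted [KLS].

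Bachman conjectured that critical surfaces are isotopic to minimal surfaces [B1]. More generally, he conjectured that a surface of topological index $n$ is isotopic to a minimal surface of index at most $n$ [B2, Conjecture 5.9]. Surfaces of every topological index exist [BJ].

To my knowledge, no result of this kind was known for any $n\ge2$. In arbitrary metrics, multiparameter Simon–Smith theory identifies the limit only after surgeries [K, WZ]. The prescribed-genus theorem of Chu–Li–Wang [CLW] assumes positive Ricci curvature, where every irreducible splitting is strongly irreducible.

### New results

**Theorem A.** *Let $M\not\cong S^3$ carry any metric, and let $H$ be an irreducible Heegaard surface of topological index $n\geq1$. Then one of the following holds.*

1. *$H$ is isotopic to a minimal surface of Morse index at most $n$.*
2. *$H$ is isotopic to the boundary of a tubular neighborhood of a one-sided minimal surface $\Gamma$, with one vertical handle attached. The double cover of $\Gamma$ is stable.*

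*The first alternative holds if $H_1(M;\mathbb Z/2)=0$, or if the genus of $H$ equals $b_1(M)$.*

Thus strong irreducibility, which says that $\mathcal D(H)$ is disconnected, is replaced by irreducibility together with non-contractibility of $\mathcal D(H)$.

**Corollary B.** *Let $S$ be a closed orientable surface of genus $k\ge1$. In every metric on $S\times S^1$, the standard Heegaard surface of genus $2k+1$ is isotopic to a minimal surface of index at most two. In particular, every Riemannian 3-torus contains an embedded minimal surface of genus three.*

*Proof.* The genus equals $b_1$, so it is minimal. Since the manifold is irreducible, so is the splitting. It is critical by Lee [L, Theorem 1.2]. Apply Theorem A. ∎

The bound two is sharp: by Montiel and Ros, some flat tori contain no genus three minimal surface of index at most one (see [KLS, §1]). For flat tori, the existence of a genus three surface was known [T].

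Theorem A follows from a statement about general surfaces. Let $\Gamma$ be a closed connected surface with closed tubular neighborhood $\pi:N\to\Gamma$. Let $D\subset\Gamma$ be a disk, and put $\Gamma^\circ=\Gamma\setminus\operatorname{int}D$. A closed surface in $\operatorname{int}N$ is an *$m$-stack over $\Gamma$* if it meets every fiber over $\Gamma^\circ$ transversally in exactly $m\ge1$ points. So a stack consists of parallel sheets outside one ball. Up to isotopy, the choices of $N$ and $D$ are immaterial.

**Theorem C.** *Let $M$ be irreducible, and let $H$ be a closed connected separating surface of topological index $n\ge1$ that is not contained in a ball. Then $H$ is isotopic to an $m$-stack over a closed connected minimal surface $\Gamma$ of index at most $n$. If $m\geq2$, then $\Gamma$, or its double cover when $\Gamma$ is one-sided, is stable.*

### Method

The new ingredient is the min-max problem of §3. A slice may carry a *label*, which is a compressing curve lying in a ball of a fixed radius $r$. We maximize area only over the unlabelled slices.

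In the Almgren–Pitts combinatorial argument, a small compressing curve then plays the same role as an area-decreasing isotopy. The reason is that curves in disjoint balls span a simplex of $\mathcal D(H)$. We obtain almost minimizing surfaces with no small essential necks outside a bounded number of balls, and then let $r\to0$.

Several other steps adapt known ideas. The initial family follows Bachman [B2], and the index deformation follows Lazer–Solimini [LS] and Marques–Neves [MN]. The two rounds of replacements and the no-folding argument in §5 follow Ketover [K], using Ilmanen's local Gauss–Bonnet estimate. The stability argument follows Wang–Zhou [WZ].

In §§3–6, $M$ and $H$ are as in Theorem C.

## 2. Quoted results

For a surface $\Sigma=\partial X$ and $h\in C^\infty(M)$, put
$$\mathcal A^h(\Sigma)=|\Sigma|-\int_Xh .$$
Nonzero $h$ is needed only for the stability assertion.

We call $\Sigma$ *$(\delta,\varepsilon)$-almost minimizing* (a.m.) in an open set $U$ if no isotopy $\psi_t$ supported in $U$ satisfies
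$$\mathcal A^h(\psi_t\Sigma)<\mathcal A^h(\Sigma)+\delta\quad(0\le t\le 1),\qquad \mathcal A^h(\psi_1\Sigma)<\mathcal A^h(\Sigma)-\varepsilon. \tag{2.1}$$

**(R) Regularity** ([CD, §§6–7]; for the local form see [WZ, §§3–4]). Suppose $\Sigma_j$ have bounded area and are $(\delta_j,\varepsilon_j)$-a.m. for area in $U$, where $\delta_j,\varepsilon_j>0$ tend to zero. Then every varifold limit is, in $U$, a smooth properly embedded minimal surface with locally constant integer multiplicity.

**(P) The constrained Plateau problem** ([CD, Lemma 7.4], [DP, Proposition 3.2 and Lemma 8.1]). Let $U$ be a sufficiently small geodesic ball with $\partial U$ transverse to $\Sigma$, and let $\delta>0$. Minimize $|\psi_1\Sigma|$ among isotopies supported in $U$ with $|\psi_t\Sigma|\le|\Sigma|+\delta$ for all $t$. Along a minimizing subsequence, $\psi_1(\Sigma\cap\overline U)$ converges as varifolds, with multiplicity one, to a stable embedded minimal surface $T$. It is smooth up to its boundary $\partial T=\Sigma\cap\partial U$.

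By the maximum principle, $T$ has no closed components, meets $\partial U$ only along $\partial T$, and does so transversally.

**(C) Compactness.** A two-sided stable minimal surface satisfies $|A|\le C/\operatorname{dist}(\cdot,\text{boundary})$ in small balls [Sc]. A minimal lamination of a punctured ball with $|A|\le C/\operatorname{dist}(\cdot,\text{center})$ extends across the center [MPR].

Consider closed connected minimal surfaces of bounded area and index at most $n$, in smoothly converging metrics. A subsequence converges in Hausdorff distance to a connected minimal surface of index at most $n$. The convergence is smooth, with finite multiplicity, outside a finite set. It is smooth everywhere if the multiplicity is one [Sh].

**(WZ) Prescribed mean curvature** ([WZ, §§1.3–1.4 and §§3–5]; used only in §6). In (R), replace area by $\mathcal A^h$, and suppose also that the sides $X_j$ converge to $X$ in $L^1$. Then the limit $(V,X)$ is a *strongly $\mathcal A^h$-stationary $C^{1,1}$ boundary* in $U$. This means:

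- $(V,X)$ is stationary for $\mathcal A^h$.
- Locally, $V$ is a sum of ordered $C^{1,1}$ graphs, which may touch or coincide, and $X$ consists of alternate complementary layers.
- Moving the top sheet up, or the bottom sheet down, does not decrease $\mathcal A^h$ to first order.

Suppose a sequence of such boundaries has bounded area and is $\mathcal A^{h_k}$-stable under flows supported in $U$, with $h_k\to0$ smoothly. Then a subsequence converges sheet by sheet in $C^1_{\rm loc}(U)$ to a smooth embedded minimal surface with multiplicity.

## 3. Min-max with labels

Fix a small $r>0$ and a function $h$ with $\int_M|h|\le1$. Write $\mathcal A=\mathcal A^h$, $P=[0,1]^n$ and $d=3^n$. An *$r$-ball* is an open geodesic ball of radius $r$.

Let $\mathcal E$ be the space of smooth embeddings $H\to M$ isotopic to the inclusion. An orientation of $H$ selects a side of each $u(H)$, so $\mathcal A$ is a continuous function on $\mathcal E$. A curve $c$ is a compressing curve of $H$ if and only if $u(c)$ is one of $u(H)$.

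An *$r$-family* is a continuous map $u:P\to\mathcal E$ together with finitely many *labels* $(O_a,c_a,B_a)$. Here $O_a\subset P$ is relatively open, $c_a$ is a compressing curve of $H$, and $B_a$ is an $r$-ball. We require:

- **(L1)** $u_x(c_a)\subset B_a$ for all $x\in O_a$.
- **(L2)** If $O_a\cap O_b\neq\emptyset$, then $[c_a]$ and $[c_b]$ are equal or adjacent in $\mathcal D(H)$.
- **(L3)** The set $O=\bigcup O_a$ contains $\partial P$, and the map $\sum\rho_a[c_a]:O\to\mathcal D(H)$ is not null-homotopic on $\partial P$. Here $\{\rho_a\}$ is a partition of unity on $O$ subordinate to $\{O_a\}$.

The map in (L3) is defined because pairwise adjacent vertices span a simplex. Different partitions of unity give linearly homotopic maps. So (L3) persists when we add labels subject to (L2). It also persists when we restrict labels to smaller open sets that still cover $\partial P$.

By (L3), the compact set $P\setminus O$ of *unlabelled* parameters is nonempty. The *height* of the family is $\max_{P\setminus O}\mathcal A(u_x)$. Let $\omega$ be the infimum of the heights of all $r$-families.

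**Lemma 3.1.** *There is $\Lambda_0$, independent of $r$ and $h$, such that some $r$-family has all areas at most $\Lambda_0$.*

*Proof.* Triangulate $\partial P$ and take a simplicial map $f:\partial P\to\mathcal D(H)$ that is not null-homotopic. Represent $f(v)$ by a curve $c_v$, with $c_v\cap c_{v'}=\emptyset$ for adjacent vertices $v,v'$. Choose a thin ball neighborhood $U_v$ of a compressing disk for $c_v$, missing $c_{v'}$ for all $v'$ adjacent to $v$.

Radial contraction in $U_v$ gives a smooth family of maps $\psi_v^t:M\to M$, $0\le t\le1$, supported in $U_v$. It starts at the identity, consists of diffeomorphisms for $t<1$, and collapses $c_v$ to a point at $t=1$.

Let $O_v\subset P$ be small neighborhoods of the dual cells in $\partial P$. Choose cutoffs $\chi_v$ equal to 1 on $O_v$, whose supports meet only for adjacent vertices. Order the vertices and, for $\tau<1$, set
$$u_x=\psi_{v_k}^{\tau\chi_{v_k}(x)}\circ\dots\circ\psi_{v_1}^{\tau\chi_{v_1}(x)}\big|_H .$$
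The Lipschitz constants, and hence the areas, are bounded independently of $\tau$.

For $x\in O_v$, the factors applied before $\psi_v$ fix $c_v$. Hence $\operatorname{diam}u_x(c_v)\le C(1-\tau)$. Take $\tau$ close to 1, and cover $\partial P$ by sufficiently small open subsets of the $O_v$, labelled by $c_v$. Then (L1) and (L2) hold, and the map in (L3) is homotopic to $f$ on $\partial P$. ∎

Put $\Lambda=\Lambda_0+3$. Then $-1\le\omega\le\Lambda_0+1$, and slices with $\mathcal A\le\omega+1$ have area at most $\Lambda$. One value of $\Lambda$ can be used for all nearby metrics.

We use grids of congruent closed cubes $q$ in $P$. Let $q^*$ be the relatively open concentric cube with $1.1$ times the side length. Let $\chi_q$ be a cutoff supported in $q^*$ and equal to 1 on $q$. Two enlarged cubes meet only when the original cubes meet, in which case we call them *neighbors*. Each cube has at most $d$ neighbors, including itself.

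Given a surface and $\varepsilon>0$, call an $r$-ball *bad* if it contains a compressing curve, or if the surface is not $(\varepsilon/(4d),\varepsilon)$-a.m. in it. Call the surface *$\varepsilon$-good* if the centers of all bad balls lie at distance less than $4r$ from some set of at most $d$ points.

**Lemma 3.2.** *An $r$-family of height less than $\omega+\varepsilon/4$ has an unlabelled $\varepsilon$-good slice with $\mathcal A\ge\omega-\varepsilon/2$.*

*Proof.* Suppose not. Then each unlabelled $x$ with $\mathcal A(u_x)\ge\omega-\varepsilon/2$ has $d$ bad balls whose centers are pairwise at least $4r$ apart. Any $r$-ball meets at most one of them.

Each of these balls has a witness: either a compressing curve, or an isotopy as in (2.1). The same witnesses work on a neighborhood $P_x$ of $x$, on which we may assume $\mathcal A<\omega+\varepsilon/4$.

The sets $O_a$, the sets $P_x$, and $\{\mathcal A<\omega-\varepsilon/2\}$ cover $P$. Take a grid so fine that each $q^*$ lies in one of these sets, and lies in some $O_a$ whenever $q$ meets $\partial P$. Classify the cubes as follows.

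- If $q^*\subset O_a$ for some $a$, call $q$ *old* and give it one such label $(q^*,c_a,B_a)$.
- Otherwise, if $\mathcal A<\omega-\varepsilon/2$ on $q^*$, call $q$ *low*.
- Otherwise, call $q$ *high*. It has $d$ bad balls with witnesses valid on $q^*$.

Discard the original labels, and go through the high cubes in turn. For each, choose one of its $d$ balls, $B_q$, disjoint from the balls of its old neighbors and from those already chosen for its high neighbors. This is possible because there are at most $d-1$ balls to avoid.

If the witness for $B_q$ is a curve $c_q$, add the label $(q^*,c_q,B_q)$. If it is an isotopy $\psi^q$, compose $u_x$ with $\psi^q_{\chi_q(x)}$.

At each $x$, the isotopies being applied have disjoint supports, and these supports miss all the label balls in force at $x$. So (L1) holds. A new label curve is disjoint from the curves of neighboring cubes, because at a common parameter their images lie in disjoint balls. So (L2) holds, and therefore so does (L3).

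At each $x$, at most $d$ isotopies are applied, and their effects on $\mathcal A$ add. An unlabelled $x$ lies either in a low cube, or in a high cube whose isotopy is performed in full. Its new value is therefore less than
$$\max\Big\{\omega-\frac\varepsilon2,\ \omega+\frac\varepsilon4-\varepsilon\Big\}+d\cdot\frac{\varepsilon}{4d}<\omega .$$
This contradicts the definition of $\omega$. ∎

**Proposition 3.3.** *There are a set $Z_r$ of at most $2d$ points, numbers $\varepsilon_j\to0$, and surfaces $\Sigma_j$ isotopic to $H$ of area at most $\Lambda$, with the following properties. Put $\Omega_r=\{\operatorname{dist}(\cdot,Z_r)>5r\}$.*

1. *For every $p\in\Omega_r$, the ball $B_r(p)$ contains no compressing curve of $\Sigma_j$, and $\Sigma_j$ is $(\varepsilon_j/(4d),\varepsilon_j)$-a.m. in it.*
2. *The surfaces and their sides converge to a pair $(V_r,X_r)$. The second variation of $\mathcal A$ at this pair has index at most $n$ on vector fields supported in $\Omega_r$.*

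*Proof.* Work in the closure of the set of pairs (surface, side), under varifold convergence and $L^1$ convergence. Use a metric that dominates differences of mass. Closed subsets of bounded mass are compact. For a fixed vector field, the first and second variations $\delta\mathcal A$ and $\delta^2\mathcal A$ along its flow are continuous on this space.

Let $\mathcal G$ be the set of limits of $\varepsilon_j$-good surfaces isotopic to $H$, of area at most $\Lambda$, with $\varepsilon_j\to0$. It is compact, and it is nonempty by Lemma 3.2.

We claim that there are $v\in\mathcal G$ and a set $Z'$ of at most $d$ points such that $\delta^2\mathcal A_v$ has index at most $n$ on fields vanishing on $B_{2r}(Z')$. The proposition follows by taking a good sequence for $v$ whose exceptional sets converge, and adding their limit to $Z'$.

Suppose the claim fails. By compactness of $\mathcal G\times M^d$, there are $\lambda>0$, $\alpha\in(0,1/4)$, and finitely many $(n+1)$-dimensional Euclidean spaces of vector fields with the following property. For any $v\in\mathcal G$ and any $d$ $r$-balls, one of these spaces $E$ consists of fields vanishing on the balls and satisfies
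$$\delta^2\mathcal A_{v'}(\xi)\le-\lambda|\xi|^2\qquad\text{for }\xi\in E,\ \operatorname{dist}(v',v)\le4\alpha. \tag{3.1}$$
Fix $t\in(0,1)$ such that flowing for time at most $t$ along a unit vector of any of these spaces moves every pair of mass at most $\Lambda+1$ by less than $\alpha/d$.

Let $\eta>0$, and take a family of height less than $\omega+\eta$. Replace its labels by the labels of the old cubes of a fine grid, as in Lemma 3.2. The compact set $\partial P\cup\{\mathcal A\ge\omega+\eta\}$ lies in $O$, so for a fine grid the height remains below $\omega+\eta$. We also make the slices vary by less than $\alpha$ on each $\overline{q^*}$.

Call $q$ *active* if it contains a slice within $2\alpha$ of some $v_q\in\mathcal G$. For each active $q$, choose a space $E_q$ as above, for $v_q$ and the label balls of the neighbors of $q$.

Process the active cubes in turn. For $x\in\overline{q^*}$, let $G_x\in E_q$ represent the first variation of the current slice. Since $\dim E_q>n$, there is a continuous nowhere vanishing $G'_x$ with $|G'_x-G_x|\le\eta$. The unit field $\xi_x=-G'_x/|G'_x|$ satisfies $\delta\mathcal A(\xi_x)\le\eta$. Flow the slice along $\xi_x$ for time $t\chi_q(x)$. This preserves the labels.

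Each slice is moved at most $d$ times, hence by less than $\alpha$ in total. So (3.1) applies throughout, and a flow for time $t'\le t$ changes $\mathcal A$ by at most $\eta t'-\lambda t'^2/2$. The final family has height less than $\omega+(d+1)\eta$.

A final unlabelled slice within $\alpha$ of $\mathcal G$ has its parameter in an active cube. It therefore satisfies
$$\mathcal A<\omega+(d+1)\eta-\lambda t^2/2 .$$
Apply Lemma 3.2 with $\varepsilon=4(d+1)\eta$. For small $\eta$, it gives an $\varepsilon$-good slice of area at most $\Lambda$ at distance at least $\alpha$ from $\mathcal G$. Letting $\eta\to0$ contradicts the definition of $\mathcal G$. ∎

## 4. Surgeries and replacements

A loop in a surface is *essential* if it is not null-homotopic in that surface. A closed surface has *type $H$* if one component is isotopic to $H$ and all the others are spheres.

Surgery along a disk with inessential boundary preserves type $H$. Indeed, on the component isotopic to $H$, it splits off a sphere and exchanges one disk for another. The two disks together bound a ball, since $M$ is irreducible. This ball does not contain the rest of the component, since $H$ lies in no ball. So the exchange is an isotopy.

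A null-homotopic loop disjoint from the surgery region stays null-homotopic. To see this, map the old surface to the new component containing the loop, sending the removed part into the new disk.

**Lemma 4.1.** *If $\Sigma$ is isotopic to $H$ and has no compressing curve in $B_r(p)$, then it has no essential loop in $B_{r/2}(p)$.*

*Proof.* Take a concentric sphere transverse to $\Sigma$, of radius between $r/2$ and $r$. Suppose some intersection circle is essential in $\Sigma$. An innermost such circle bounds a disk in the sphere whose interior meets $\Sigma$ only in inessential circles. Remove these by disk exchanges, starting with one that is innermost on $\Sigma$. This produces a compressing disk, contrary to hypothesis.

So all the circles bound disks in $\Sigma$. The complement of these disks is connected and misses the sphere. If it were inside the sphere, surgery along the circles would put a copy of $H$ in a ball. Hence $\Sigma\cap B_{r/2}(p)$ lies in a disjoint union of disks of $\Sigma$. ∎

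**Lemma 4.2.** *Let $S_k$ be surfaces of type $H$, and let $\rho>0$.*

*(a) Let $K'$ be a neighborhood of a compact set $K$. Suppose that $|S_k\cap K'|\to0$, and that $S_k$ has no essential loop of diameter less than $\rho$ in $K'$. Given $\sigma>0$, for large $k$ we can change $S_k$ into a surface of type $H$ disjoint from $K$. All changes occur within distance $\sigma$ of $S_k\cap K'$.*

*(b) Suppose that $S_k$ has no essential loop of diameter less than $\rho$, and converges as varifolds to a smooth closed surface $S$ with multiplicity one. Suppose each component of $S$ has a point near which all $S_k$ agree with $S$. Then $S$ has type $H$. Every neighborhood of an essential loop of $S$ contains an essential loop of some $S_k$.*

*Proof.* We perturb cell decompositions by diffeomorphisms $\phi_a$ close to the identity. Here $a$ ranges over a finite-dimensional ball with a smooth compactly supported probability density, and $a\mapsto\phi_a(p)$ is a submersion for each $p$. Transversality holds for almost every $a$.

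For a smooth arc $e$, the coarea formula expresses the mean of $\#(\phi_a(e)\cap S_k)$ as the integral over $S_k$ of a fixed continuous function of the tangent plane, supported near $e$. This mean is therefore continuous under varifold convergence.

(a) Triangulate $M$ finely, and consider the tetrahedra meeting $K$. For large $k$, some perturbation makes all their edges miss $S_k$. Their faces then meet $S_k$ in small, hence inessential, circles. Surger along these, innermost first. The components inside the tetrahedra are spheres, and we discard them.

(b) Write $S_k=\partial X_k$. After passing to a subsequence, $X_k\to X$ in $L^1$. The function $1_X$ is locally constant off $S$. It jumps across every component of $S$, because it jumps near one point of each.

Decompose a thin tubular neighborhood of $S$ into prisms over a fine triangulation of $S$, and triangulate its complement finely. Each edge $e$ meets $S$ in $i(e)\in\{0,1\}$ points.

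By $L^1$ convergence at the endpoints of $\phi_a(e)$, the number $\#(\phi_a(e)\cap S_k)$ has the parity of $i(e)$ with probability tending to one. Its mean tends to $i(e)$. It therefore equals $i(e)$ with probability tending to one. Fix a perturbation for which this holds for all edges.

Each vertical face of a prism now meets $S_k$ in one arc and some circles. The other faces meet it only in circles. Surger along all the circles, which are inessential. The closed components inside cells are spheres.

Each prism contains one further piece, bounded by a single inessential circle. This piece is a disk, since surgery on that circle closes it up inside a ball. The union of these disks is isotopic to $S$ by a cell-preserving isotopy. So $S$ has type $H$.

Finally, an essential loop of $S$ can be pushed into the faces of the prisms it meets. The corresponding loop of arcs lies in $S_k$. It is essential in the surgered surface, and hence in $S_k$. ∎

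In the next lemma, a.m. refers to area.

**Lemma 4.3.** *Let $\Sigma$ have type $H$. Let $U_i$ be finitely many small geodesic balls of radius at most $s$, with disjoint closures and boundaries transverse to $\Sigma$. Suppose $\Sigma$ has no essential loop in any of the concentric balls of radius $2s$.*

*Given $\delta,\varepsilon>0$, let $T_i$ be given by (P) in $U_i$ with constraint $\delta/4$. Let $\Sigma^*$ be obtained from $(\Sigma\setminus\bigcup U_i)\cup\bigcup T_i$ by rounding the corners, as described below, in a sufficiently thin neighborhood. Then:*

1. *$\Sigma^*$ has type $H$, and $|\Sigma^*|\le|\Sigma|+\varepsilon$.*
2. *If $\Sigma$ has no essential loop in $B_R(p)$, then $\Sigma^*$ has none in $B_{R-3s}(p)$.*
3. *If $\Sigma$ is $(\delta,\varepsilon)$-a.m. in $B_R(p)$, then $\Sigma^*$ is $(\delta/2,2\varepsilon)$-a.m. in $B_{R-3s}(p)$.*

*Proof.* Near a corner circle, use coordinates $(\theta,x,v)$, where $x$ is the signed distance to $\partial U_i$. By transversality, the surface is a piecewise smooth graph $v=f(\theta,x)$ with $f(\theta,0)=0$ and $|f|\le L|x|$. Let $\zeta$ be a cutoff supported in $(-1,1)$ and equal to 1 near 0. The rounded surface is the graph of $(1-\zeta(x/\eta))f$.

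Let $\beta$ be a cutoff equal to 1 on $[-L,L]$, with $v\beta'(v)\le0$. The smooth maps
$$\Phi_t(\theta,x,v)=\big(\theta,\ x,\ (1-t\zeta(x/\eta)\beta(v/\eta))\,v\big)$$
are diffeomorphisms for $t<1$, and $\Phi_1$ performs the rounding. They are uniformly Lipschitz, so they change the area of the cornered surface by $O(\eta)$.

Follow the $k$-th minimizing isotopy in $U_i$ by $\Phi_t$ for $t\le 1-1/k$. This gives isotopies supported in slightly larger disjoint balls $U_i^+$. Perform them successively for any subcollection of the balls. For small $\eta$ and large $k$, the area stays below $|\Sigma|+\delta/2$ and ends below $|\Sigma|+\min(\varepsilon,\delta)/4$. The final surfaces converge to $\Sigma^*$ in the chosen balls.

Use all the balls, and call the final surfaces $S_k$. A sufficiently small loop of $S_k$ either lies in the unchanged part of $\Sigma$, or comes from a loop in one of the balls of radius $2s$. So it is inessential. Every component of $\Sigma^*$ leaves $\bigcup\overline{U_i^+}$, provided the $U_i^+$ are close enough to the $U_i$. Lemma 4.2(b) now gives (1). It also gives (2), since the isotopies move points by less than $3s$.

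For (3), suppose $\psi$ violates the asserted property of $\Sigma^*$. Perform the isotopies in those $U_i^+$ that meet $B_{R-3s}(p)$, and then perform $\psi$. The combined isotopy is supported in $B_R(p)$. By varifold convergence, for large $k$ it satisfies (2.1) for $\Sigma$, a contradiction. ∎

## 5. Proof of Theorem C, except for stability

In this section $h=0$.

### Step 1. The limit $r\to0$

By (R), $V_r$ is a smooth minimal surface with multiplicity in $\Omega_r$. It has mass at most $\Lambda$ and index at most $n$ there. The multiplicities do not affect the index, since they are constant on components.

Choose $r\to0$ along a sequence for which $Z_r$ converges. The surface $V_r$ cannot be unstable in $n+1$ disjoint balls in $\Omega_r$. So, after passing to a subsequence, there is a finite set $Z\supset\lim Z_r$ such that every point outside $Z$ has a ball in which $V_r$ is eventually stable.

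By (C), a subsequence converges smoothly, with multiplicity, on $M\setminus Z$. The limit is a properly embedded minimal surface of area at most $\Lambda$ and index at most $n$.

Having finite index, the limit is stable in small punctured balls about the points of $Z$. It is two-sided there, because punctured balls are simply connected. By (C), its closure is a smooth closed minimal surface $\Gamma_0$. Points have zero capacity, so $\Gamma_0$ has index at most $n$.

### Step 2. Fixing $r$

In each component of $\Gamma_0$, choose a connected finite graph whose complement is an open disk. Choose it with smooth edges, without loop edges, and disjoint from $Z$. Let $G_0$ be the union of these graphs.

Let $\pi:N\to\Gamma_0$ be a thin closed tubular neighborhood. Let $N'$ be the disjoint union of $N$ and small closed balls about the points of $Z\setminus\Gamma_0$. The *wall* $Y=\pi^{-1}(G_0)$ is a union of rectangular strips, one over each edge.

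Fix $r$ so small that:

- $\operatorname{spt}V_r\cup(M\setminus\Omega_r)\subset\operatorname{int}N'$;
- the $2r$-neighborhood of $Y$ lies in $\Omega_r$;
- over a neighborhood of $G_0$, the surface $F=\operatorname{spt}V_r\cap\Omega_r$ is transverse to the fibers and is a finite covering.

Then $G=F\cap Y$ is a finite graph covering $G_0$. Take the sequence $\Sigma_j$ of Proposition 3.3 for this $r$. By Lemma 4.1, it has no essential loop in $B_{r/2}(p)$ for $p\in\Omega_r$.

### Step 3. Two rounds of replacements

Put $s=r/100$. Cover $G$ by two finite families of geodesic balls centered on $G$, of radius at most $s$, each family having disjoint closures. Arrange that the boundary spheres of the second family miss the vertices and cross the edges transversally. To do this, put a ball of the first family at each vertex and alternate along the edges. Each of the finitely many *crossing points* then lies inside a ball of the first family.

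Apply Lemma 4.3 to $\Sigma_j$ in the first family, and then to the result in the second family. Generic radii give the required transversality for all $j$. Let the rounding widths tend to zero, and call the final surfaces $S_j$. They have type $H$, and have no essential loop of diameter less than $r/4$ meeting $\Omega_r$.

After each round, the surfaces still converge to $V_r$. Indeed, by Lemma 4.3(3) and (R), any limit is a smooth minimal surface near each closed ball, and it agrees with $V_r$ outside the closed balls. A small ball contains no closed minimal surface. Unique continuation therefore gives equality inside, including multiplicities.

By (C) and the monotonicity formula, each replacement converges smoothly, as a union of graphs, in the interior of its ball. Thus $S_j$ converges smoothly near every point of $G$ other than the crossing points.

### Step 4. No folding at a crossing point

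Let $q\in G\cap\partial U$, where $U$ belongs to the second family. Let $T_j$ be the minimal surface inserted in $U$, and let $k$ be the multiplicity of $V_r$ at $q$. Choose coordinates $(x,y,z)$ centered at $q$ in which $F=\{z=0\}$ and $Y=\{y=0\}$. Take $x$ to be the signed distance to $\partial U$, negative in $U$.

Near $q$, the surface from the first round consists of $k$ graphs converging smoothly to $F$. Hence $\partial T_j$ consists there of $k$ smoothly converging arcs. Also, $T_j$ converges to $F\cap\overline U$ in the Hausdorff sense near $q$. Otherwise monotonicity would put a definite amount of area away from $F$.

**Claim.** The integrals $\int_{T_j}|A|^2$ over a fixed neighborhood of $q$ are uniformly bounded.

Write $T=T_j$. Put $\psi=(\rho^2-\operatorname{dist}(q,\cdot)^2)_+$ and $\varphi=\psi^2$. Take $\rho$ so small that the squared distance from $q$ is strictly convex along each of the $k$ boundary arcs in $B_{2\rho}(q)$.

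For almost every $t>0$, the surface $T_t=T\cap\{\varphi\ge t\}$ has at most $2k$ corners. At most $k$ of its boundary circles meet $\partial T$. Its genus is at most that of $H$, by Lemma 4.3(1).

Let $\kappa$ be the curvature in $M$ of the level curves of $\varphi|_T$. By Fenchel's inequality in coordinates, the number of remaining boundary circles is at most $C\int_{T\cap\{\varphi=t\}}(1+|\kappa|)$. The Gauss equation and Gauss–Bonnet now give
$$\int_{T_t}|A|^2\le C+C\int_{T\cap\{\varphi=t\}}(1+|\kappa|).$$
We have $|\kappa|\,|\nabla^T\varphi|\le|\nabla^2\varphi|+2|A|\,|\nabla\varphi|$. Integrating in $t$ and using the coarea formula yields
$$\int_T\psi^2|A|^2\le C+C\int_T\psi|A| .$$
Cauchy–Schwarz and the area bound prove the claim.

Pass to a subsequence for which the measures $|A|^2\,d\mathrm{area}$ on $T_j$ converge near $q$ to a finite measure $\mu$. Choose a very small $y_0$ such that $(0,y_0,0)$ is not an atom of $\mu$. Put
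$$Q=\{|x|\le\eta,\ |y-y_0|\le\eta,\ |z|\le\eta\}.$$
Then $\limsup|T_j\cap Q|\le C\eta^2$. By coarea and Cauchy–Schwarz, there is a plane $\{y=y_j\}$ transverse to $T_j$, with $|y_j-y_0|<\eta$, such that
$$\int_{T_j\cap Q\cap\{y=y_j\}}(1+|A|)\le C\big(\eta+\mu(Q)^{1/2}\big)+o(1).$$
Fix $\eta$ so that the right side is very small.

Exactly $k$ curves of this section enter $Q$ through $\{x=-\eta\}$, with nearly horizontal tangent planes. By the last estimate, the tangent planes remain nearly horizontal along these curves. They are therefore graphs over $x$ of small slope, and they continue until they reach $\partial T_j$ at $x=0$.

The section contains exactly $k$ points of $\partial T_j$. So these curves match the $k$ arcs outside $U$ bijectively, and all other components of the section in $Q$ are circles. The plane is transverse to the corner curves. Hence a sufficiently thin rounding preserves this description.

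Move $\{y=y_j\}$ to $Y$ near $Q$ by a cut-off translation in $y$, and apply this diffeomorphism to $S_j$. It preserves $F$, and it is $C^1$-close to the identity because $y_0$ and $\eta$ are small. Do this at every crossing point.

There is now a fixed neighborhood $W$ of $G$ in which $S_j$ converges to $F$ in the Hausdorff sense. In $W$, the surface $S_j$ is transverse to the wall and is a union of graphs near the vertices of $G$. It meets each strip there in arcs joining the two vertical sides, together with small inessential circles.

### Step 5. Conclusion

Choose a neighborhood $W_0\Subset W$ of $G$. The compact set
$$K=\overline{M\setminus N'}\ \cup\ (Y\setminus W_0)$$
lies in $\Omega_r$ and misses $F$. Take a neighborhood $K'$ of $K$ with closure in $\Omega_r\setminus F$. For large $j$, the set $S_j\cap K'$ misses $W$. So Lemma 4.2(a) makes $S_j$ disjoint from $K$ without changing it in $W_0$. Then surger along the small circles in the wall.

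The result has a component $H'$ isotopic to $H$. Since $H$ lies in no ball, $H'$ lies in $\pi^{-1}(\Gamma)$ for a component $\Gamma$ of $\Gamma_0$. For the same reason, $H'$ meets $Y$.

It meets each strip only in arcs joining the two vertical sides. Straighten these arcs, and then straighten $H'$ near $Y$. This makes $H'$ a covering over a thin regular neighborhood of $G_0\cap\Gamma$. The complement of that neighborhood is a disk, so $H'$ is an $m$-stack over $\Gamma$.

For later use, note that $|\Gamma|\le\Lambda$. Also, $m$ is at most the number $\ell$ of sheets of $V_r$ over $\Gamma$, counted with multiplicity.

## 6. Stability when $m\ge2$

The stability assertion of Theorem C is equivalent to
$$\int_\Gamma\big(|A|^2+\operatorname{Ric}(\nu,\nu)\big)\phi^2\le\int_\Gamma|\nabla\phi|^2\quad\text{for all functions }\phi\text{ on }\Gamma. \tag{6.1}$$
In the one-sided case, this is because the first eigenfunction on the double cover is invariant under the deck transformation.

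**Lemma 6.1.** *Let $\Gamma'\subset\Gamma$ be open and connected. Let $L_k$ be linear divergence-form operators whose coefficients converge uniformly to those of $-\Delta-|A|^2-\operatorname{Ric}(\nu,\nu)$. Suppose $L_kw_k\ge0$ weakly, for $C^1$ functions $w_k\ge0$ that are not identically zero. Then (6.1) holds for all $\phi$ compactly supported in $\Gamma'$.*

*Proof.* The weak Harnack inequality gives $w_k>0$. Test with $\phi^2/w_k$, absorb the terms containing $\phi\nabla\log w_k$ by Cauchy–Schwarz, and let $k\to\infty$. ∎

Let $\mathcal M$ be the Euler–Lagrange operator of area for normal graphs over $\Gamma$. If $u^1,u^\ell\to0$ in $C^1$, then
$$\mathcal M(u^\ell)-\mathcal M(u^1)=L_k(u^\ell-u^1)$$
for operators as in the lemma. For top and bottom sheets, this expression does not depend on the local choice of normal.

### Bumpy metrics

Suppose no closed immersed minimal surface has a nonzero Jacobi field. Then the set $\mathcal L$ of closed connected embedded minimal surfaces of area at most $\Lambda$ and index at most $n$ is finite [Sh].

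For each $\Gamma\in\mathcal L$, choose two small balls $B^\pm_\Gamma$ centered on $\Gamma$. Make all their closures disjoint, each meeting $\Gamma$ in a disk and missing the other members of $\mathcal L$. If $\Gamma$ violates (6.1), make them so small that some violating $\phi$ is supported away from their closures. This is possible because points have zero capacity.

Choose a smooth $h$ that is positive on the balls $B^+_\Gamma$, negative on the balls $B^-_\Gamma$, and zero elsewhere. Apply Proposition 3.3 to $\mathcal A^{rh}$.

Step 1 of §5 goes through with (WZ) in place of (R) and stable compactness. The index bound passes to the limit because $\delta^2\mathcal A^{rh}$ converges to the second variation of area. We obtain $C^1$ convergence outside a finite set $Z$ to a closed minimal surface $\Gamma_0$, whose components belong to $\mathcal L$.

In Step 2, choose $G_0$, $N$ and $r$ so that the $2r$-neighborhood of $Y$ misses $\operatorname{spt}h$. There the functional is area, so Steps 3 and 4 apply unchanged. Away from the wall, Step 5 uses only vanishing area and the absence of small essential loops.

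Thus $H$ is isotopic to an $m$-stack over a component $\Gamma$, with $m\le\ell$. Pass to a subsequence of $r\to0$ along which $\Gamma$, $m$ and $\ell$ are constant.

Suppose that $m\ge2$ and that (6.1) fails. Choose a violating $\phi$ supported away from $Z\cup\overline{B^+_\Gamma}\cup\overline{B^-_\Gamma}$. Write the sheets of $V_r$ locally as $u^1\le\dots\le u^\ell$, and put $w=u^\ell-u^1$.

Let $\sigma_+=1$ if the region above the top sheet lies outside $X_r$, and let $\sigma_+=-1$ otherwise. Define $\sigma_-$ in the same way for the region below the bottom sheet. Let $\tilde h$ be $rh$ times the volume density in normal coordinates. Strong stationarity gives, weakly,
$$\mathcal M(u^\ell)\ge\sigma_+\tilde h(\cdot,u^\ell),\qquad-\mathcal M(u^1)\ge\sigma_-\tilde h(\cdot,u^1). \tag{6.2}$$

If $\ell$ is even, then $\sigma_+=\sigma_-=:\sigma$. This sign is locally constant, and we may assume it does not depend on $r$. If $\ell$ is odd, then $\sigma_-=-\sigma_+$, and we set $\sigma=1$.

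Choose a connected open set $\Gamma'\Subset\Gamma\setminus(Z\cup\overline{B^{-\sigma}_\Gamma})$ that contains $\operatorname{spt}\phi$ and meets $B^\sigma_\Gamma$. Add the inequalities (6.2) on $\Gamma'$, for small $r$.

*Even $\ell$.* The right side is nonnegative, and it is positive somewhere. So $w$ is a supersolution and is not identically zero.

*Odd $\ell$.* The right side is at least $-Crw$, so $w$ is again a supersolution of an operator as in Lemma 6.1. Suppose $w\equiv0$. Then (6.2) gives $\mathcal M(u^1)=\sigma_+\tilde h$, whereas stationarity of the whole pair gives $\ell\,\mathcal M(u^1)=\sigma_+\tilde h$. Since $\ell\geq2$, this is impossible where $h\ne0$.

In both cases, Lemma 6.1 contradicts the choice of $\phi$. This proves Theorem C for bumpy metrics, with $|\Gamma|\le\Lambda$.

### Arbitrary metrics

Approximate the metric smoothly by bumpy metrics [W]. We obtain $m_k$-stacks over surfaces $\Gamma_k$ of uniformly bounded area and index at most $n$. By (C), a subsequence converges with some multiplicity $\mu$ to a connected minimal surface $\Gamma$ of index at most $n$.

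Choose a disk $D\subset\Gamma$ whose interior contains the points of non-smooth convergence. Place the exceptional ball of the stack over $\Gamma_k$ inside $\pi^{-1}(\operatorname{int}D)$, and shrink its sheets towards $\Gamma_k$. For large $k$, this exhibits $H$ as a $\mu m_k$-stack over $\Gamma$.

If $\mu\ge2$, apply Lemma 6.1 to the difference of the top and bottom sheets of $\Gamma_k$. This gives (6.1) away from a finite set, and hence everywhere.

If $\mu=1$, the convergence is smooth. Either $m_k=1$ for infinitely many $k$, and there is nothing more to prove, or (6.1) passes from $\Gamma_k$ to $\Gamma$. This completes the proof of Theorem C. ∎

## 7. Proof of Theorem A

It remains to determine which stacks are irreducible Heegaard surfaces.

**Lemma 7.1.** *Let $X$ be a handlebody. Let $Q\subset X$ be an $I$-bundle over a compact connected nonplanar surface. Suppose its horizontal boundary is $Q\cap\partial X$ and its vertical boundary $R$ is its frontier in $X$. Suppose also that $Q$ is a product or that $R$ is connected. Then there is a disk $E\subset\overline{X\setminus Q}$ whose boundary consists of a spanning arc of an annulus of $R$ and an arc in $\partial X$.*

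*Proof.* Suppose the core of an annulus of $R$ bounds a disk outside $Q$. Attach a neighborhood of that disk to $Q$, extending the bundle over a capping disk. Cut $X$ along the two new frontier disks, and keep the component containing the bundle. This gives the same situation with fewer annuli. A disk $E$ found in the new situation can be pushed off the cutting disks, and then serves for the original one.

The annuli cannot all disappear in this way, because an $I$-bundle over a closed surface is not a handlebody. Since the base is not a disk, $R$ is incompressible in $Q$. We may therefore assume that $R$ is nonempty and incompressible in $X$.

Incompressible annuli in a handlebody are boundary compressible. So there is a disk $E$ of the required form on one side of $R$. We check that it is not in $Q$.

If $Q$ is a product, the ends of a spanning arc lie in different components of $Q\cap\partial X$, which excludes $E\subset Q$. If $R$ is connected, its core vanishes in $H_1(Q;\mathbb Z/2)$. It therefore cannot meet the boundary of a disk in $Q$ exactly once. ∎

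Let $H$ be as in Theorem A. By Haken's lemma, $M$ is irreducible. Also, $H$ lies in no ball. Otherwise the complement of that ball would lie in a handlebody and be a ball itself, forcing $M\cong S^3$.

By Theorem C, we may take $H$ to be an $m$-stack over a minimal surface $\Gamma$ of index at most $n$. The surface $\Gamma$ is not a sphere, since $N$ would then lie in a ball. Put $B=\pi^{-1}(D)$. The $m$ circles of $H\cap\partial B$ cut $\partial B$ into $m-1$ annuli and two disks $\Delta_\pm$.

**Case 1: $m=1$.** The circle $H\cap\partial B$ bounds the disks $\Delta_\pm$ on opposite sides of $H$, so it is inessential. Since $\Gamma^\circ$ is not a disk, $H\cap B$ is a disk. Hence $H$ is isotopic to $\Gamma$, which is alternative (1).

From now on $m\ge2$, so the stability assertion of Theorem C applies. If $\Gamma$ is one-sided, then $m$ is even, since a middle sheet would be nonorientable.

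**Case 2: $\Gamma\cong\mathbb{RP}^2$.** The sphere $\partial N$ bounds a ball, so $M\cong\mathbb{RP}^3$. By Bonahon–Otal [BO], its only irreducible Heegaard surface is the standard torus. This torus is $\partial N$ with a vertical handle attached, so alternative (2) holds.

In the remaining cases, let $S$ be the outermost component of $H\setminus\operatorname{int}B$ adjacent to $\Delta_+$. It has positive genus. Let $X_0$ be the handlebody containing $\Delta_+$, and let $X_1$ be the other one.

Let $C_0$ be the closure of the component of $M\setminus(B\cup H)$ adjacent to $\Delta_+$. It is a component of $X_0$ cut along one or both of $\Delta_\pm$, so it is a handlebody. Its boundary, being connected, is $S$ capped off by disks.

On the other side of $S$ lies an $I$-bundle $Q\subset X_1$ between consecutive sheets. Its frontier is $R=Q\cap\partial B$. Lemma 7.1 provides a disk $E$, and we may assume that its spanning arc is a fiber.

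**Case 3: $\Gamma$ is two-sided, or $m\ge4$.** Here $Q=S\times I$. Choose a meridian disk of $C_0$ with nonseparating boundary $a\subset S$. Choose a properly embedded arc $b\subset S$ that crosses $a$ exactly once, with both ends on the annulus met by $E$.

The rectangle $b\times I$, together with two parallel copies of $E$, forms a disk in $X_1$. Its boundary meets $a$ exactly once, so $H$ is stabilized. The genus of $H$ is at least two, because it contains two disjoint copies of $S$. Hence $H$ is reducible, a contradiction.

**Case 4: $\Gamma$ is one-sided and $m=2$.** Here $Q$ is the twisted $I$-bundle over $\Gamma^\circ$, and $\partial R=\partial\Delta_+\cup\partial\Delta_-$. The frontier in $X_1$ of a regular neighborhood of $Q\cup E$ is a disk. Its boundary $c$ is the band sum of $\partial\Delta_+$ and $\partial\Delta_-$ along the arc $E\cap H$.

The corresponding band sum of $\Delta_+$ and $\Delta_-$ is a disk in $X_0$ bounded by $c$. By irreducibility, $c$ is inessential. The side of $c$ containing $S$ has positive genus, so the other side is a disk. It follows that the rest of $X_1$ is a ball, and $X_1$ is isotopic to $Q$.

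Thus $H$ is isotopic to $\partial\,\pi^{-1}(\Gamma^\circ)$. This is $\partial N$ with one vertical handle attached, so alternative (2) holds.

Finally, suppose alternative (2) holds and $H$ has genus $g$. Then $\overline{M\setminus N}$ is a handlebody of genus $g-1$. Two copies of it give a Heegaard splitting of the connected double cover $\widetilde M$ dual to $\Gamma$. Hence $H_1(M;\mathbb Z/2)\ne0$ and $b_1(M)\le b_1(\widetilde M)\le g-1$. This proves the last assertion of Theorem A. ∎

**Remark.** For reducible Heegaard surfaces and for non-Heegaard surfaces, we obtain only the conclusion of Theorem C, which is weaker than Bachman's conjecture. We also do not decide whether alternative (2) is ever needed when $n\ge2$.
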